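# Almost sure well-posedness of the cubic Schrödinger half-wave equation at every positive regularity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Camps, Gassot and Ibrahim proved that the cubic Schrödinger half-wave equation is almost surely locally well-posed for Wiener randomized data in $\mathcal H^s$, $s>13/28$. With the same randomization, we prove this for every $s>0$. In fact, slightly more than half a logarithmic derivative above $L^2$ suffices. We also show that the statement fails for every $s<0$. The proof sums the whole Picard expansion and uses no dispersion in the randomized variables. It therefore also gives almost sure local well-posedness at arbitrarily small positive regularity for NLS on $\mathbb R^d$, in every dimension and for every odd power.

## 1. Introduction

Consider
$$i\partial_tu+(\partial_x^2-|D_y|)u=\mu|u|^2u,\qquad (x,y)\in\mathbb R^2,\quad \mu\in\mathbb R\setminus\{0\}.\tag{1}$$
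Solutions are understood in the Duhamel sense. We use the norms
$$\|f\|_{\mathcal H^s}=\|(1+\xi^2+|\eta|)^s\hat f\|_{L^2},\qquad \|f\|_{\mathcal L^\gamma}=\|\log^\gamma(e+|D_y|)f\|_{L^2}.$$
For $s>0$ we have $\mathcal H^s=L^2_xH^s_y\cap H^{2s}_xL^2_y\subset\mathcal L^\gamma$ for every $\gamma$.

Fix a smooth $\varphi\ge0$, supported in $[-1,1]$ and equal to $1$ near $0$, with $\sum_k\varphi(\cdot-k)=1$. Let $P_k=\varphi(D_y-k)$, and let $(g_k)$ be independent standard complex Gaussians. Set
$$f^\omega=\sum_kg_k(\omega)P_kf,\qquad f_N^\omega=\sum_{|k|<N}g_k(\omega)P_kf.$$
For $y\in\mathbb R^d$ we use the same notation, with the tensor product cutoff, $k\in\mathbb Z^d$ and $|k|=\max_i|k_i|$.

### Previous results

Equation (1) is locally well-posed in $\mathcal H^s$ for $s>1/2$, by Bahri, Ibrahim and Kikuchi [1]. The scaling-critical index is $1/4$, and Kato [13] proved norm inflation below it.

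Camps, Gassot and Ibrahim [5, Theorem 1.1] treated $f\in\mathcal H^s$ with $13/28<s\le1/2$. They proved that the solutions with data $f_N^\omega$ exist on a common random interval and converge to a solution with data $f^\omega$. The convergence is in mean square in
$$X^{s,\sigma}=C_t\mathcal H^s\cap L^8_tL^4_xW_y^{\sigma,\infty}$$
for some $\sigma\in(0,s)$. They asked whether the threshold can be lowered to $1/4$. To my knowledge, theirs is the best previous result for (1).

For the cubic NLS on $\mathbb R^d$, $d\ge3$, with unit-scale Wiener randomization, the theory began with Bényi, Oh and Pocovnicu [2, 3]. The best range I know is $s>\max\{\frac{d-3}4,\frac{d-4}2\}$, due to Casteras, Földes and Uraltsev [7]. It covers both local well-posedness and small-data scattering.

### New results

**Theorem A.** *Let $X=\mathcal H^s$ with $0<s\le1/2$, or $X=\mathcal L^\gamma$ with $\gamma>1/2$. Let $0\neq f\in X$. There is a random time $T^\omega$ with*
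$$\mathbb P(T^\omega<T)\le C\exp\big(-cT^{-1/2}\|f\|_X^{-2}\big)\qquad(T>0),$$
*where $C,c>0$ do not depend on $f$, such that the following holds almost surely on $[-T^\omega,T^\omega]$.*

1. *Equation (1) has solutions $u$ and $u_N$ ($N\ge1$), with data $f^\omega$ and $f_N^\omega$, in the space*
$$C_tL^2\cap L^8_tL^4_xL^2_y\cap L^8_tL^4_xL^\infty_y .$$
*They are unique in this space, and $u_N\to u$ in it. Moreover $u_N\in C_tL^2_xH^m_y$ for every $m$.*
2. *If $X=\mathcal H^s$, then $u,u_N\in X^{s,\sigma}$ for every $\sigma\in(0,s)$. The norm $\|u-u_N\|_{X^{s,\sigma}}$ tends to $0$ almost surely and in $L^p(\Omega)$ for every $p<\infty$.*

Multiplying by a smooth cutoff $\chi(t/T^\omega)$ gives convergence in expectation on any deterministic interval, which is the formulation in [5]. The threshold $0$ cannot be lowered:

**Theorem B.** *There exist $f\in\bigcap_{\gamma<0}\mathcal L^\gamma\subset\bigcap_{s<0}\mathcal H^s$ and a Schwartz function $\psi$ with the following property. Almost surely there are times $t_N\to0^+$ such that, for large $N$, the smooth solution $u_N$ of (1) with data $f_N^\omega$ exists on $[0,t_N]$, and*
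$$|\langle u_N(t_N),\psi\rangle|\to\infty .$$

Thus no subsequence of $(u_N)$ converges in $C([0,T];\mathcal S')$ for any $T>0$, even after multiplication by time-dependent phases. For (1), the range $0\le\gamma\le1/2$, which includes $s=0$, is not decided here.

The proof of Theorem A also gives the following.

**Theorem C.** *Let $d\ge1$, let $\kappa\ge3$ be odd, let $\mu\in\mathbb C\setminus\{0\}$, and let $\Phi:\mathbb R^d\to\mathbb R$ be any measurable function. Consider*
$$i\partial_tu=\Phi(D_y)u+\mu|u|^{\kappa-1}u,\qquad y\in\mathbb R^d.\tag{2}$$
*Let $0\ne f\in X$, where $X=H^s$ with $0<s<1$, or $X=\mathcal L^\gamma$ with $\gamma>1/2$.*

1. *Almost surely, (2) has unique solutions $u,u_N\in C_tL^2\cap L^\kappa_tL^\infty_y$ with data $f^\omega,f_N^\omega$ on a common interval $[-T^\omega,T^\omega]$, where*
$$\mathbb P(T^\omega<T)\le C\exp\big(-cT^{-2/(\kappa-1)}\|f\|_X^{-2}\big).$$
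*We have $u_N\to u$ in this space, and also in $C_tH^s$ if $X=H^s$.*
2. *Suppose $\Phi(\eta)=|\eta|^2$ and $\kappa\ge1+4/d$. With probability at least $1-C\exp(-c\|f\|_X^{-2})$, the solution $u$ is global and scatters in $L^2$, and in $H^s$ if $X=H^s$.*

The condition $\gamma>1/2$ is sharp in Theorem C(1); see the end of Section 4.

### Method and credits

We expand the solution in Picard trees and prove that, with high probability, every tree with $n$ leaves is bounded by $C^n$. Gaussian moment bounds alone give $(C\sqrt n)^n$, which cannot be summed. For data of frequency at most $N$, however, they are efficient on trees with up to about $\log N$ leaves. We cut larger trees deterministically into trees of that size. The cutting uses Bernstein's inequality so rarely that its cost per leaf is small. We alternate these two steps along the scales $N_l=2^{2^l}$.

Several ingredients have precedents.

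- Tree expansions for NLS appear in Christ [8], and finite random expansions in [3, 7].
- Conditioning on lower frequencies, scale by scale, comes from Bringmann [4] and Deng, Nahmod and Yue [10]. The latter also work with tensors and pairings.
- The scales $2^{2^l}$ are those of Paley, Salem and Zygmund; see [12].
- Lemma 1 is in the spirit of Siegel's small-divisor count [15] and uses the heavy-path decomposition of [16].
- Theorem B uses the ODE approximation of [9], carried out in the Wiener algebra as in [6]. A related obstruction below $L^2$, the nonexistence of Wick powers, was found in [14].

## 2. Three lemmas

### Setting

Let $y\in\mathbb R^d$ and fix $2\le q,r,p_0<\infty$. Put
$$S_p=L^q_tL^r_xL^p_y,\qquad S=S_{p_0}\cap S_\infty,\qquad \|u\|_S=\max(\|u\|_{S_{p_0}},\|u\|_{S_\infty}).$$
The variable $x$ may be absent. No constant in Sections 2 and 3 depends on the time interval or on the normalization of its measure. By Hölder's inequality, $\|u\|_{S_p}\le\|u\|_S$ for $p\ge p_0$.

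We say that $u$ has *width at most $L$* if its Fourier transform in $y$ is supported in a cube of side $L$, with any center. Bernstein's inequality then gives, uniformly in $p$,
$$\|u\|_{S_\infty}\le C_dL^{d/p}\|u\|_{S_p}.\tag{3}$$

Let $\mathcal B:S^\kappa\to S_{p_0}$ be linear or conjugate-linear in each argument. We assume:

**(B1)** For every $j$, $\ \|\mathcal B(u_1,\dots,u_\kappa)\|_{S_{p_0}}\le\|u_j\|_{S_{p_0}}\prod_{i\ne j}\|u_i\|_S$.

**(B2)** If each $u_i$ has width at most $L_i$, then $\mathcal B(u_1,\dots,u_\kappa)$ has width at most $\sum_iL_i$.

A *tree* is a finite ordered rooted tree in which each vertex has $\kappa$ children or none. A tree with $n$ leaves has $(n-1)/(\kappa-1)$ internal vertices. It is determined by recording, in depth-first order, which vertices are leaves. Hence there are at most $4^n$ such trees.

Given inputs $v_1,\dots,v_n\in S$ of finite width, define $\mathcal B_\tau(v_1,\dots,v_n)\in S$ by placing them at the leaves of $\tau$ and applying $\mathcal B$ at each internal vertex. A *subtree* consists of a vertex and all its descendants.

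### Cutting a large tree

**Lemma 1.** *Let $m\ge1$ and $L\ge2$. Let $\tau$ have $n$ leaves, each carrying an input of width at most $L$. Let $\tau_1,\dots,\tau_J$ be the maximal subtrees with at most $m$ leaves; they partition the leaves of $\tau$. Then*
$$\|\mathcal B_\tau\|_S\le\exp\Big(C_d\frac nm\log(mL)\Big)\prod_{i=1}^J\|\mathcal B_{\tau_i}\|_S .$$

*Proof.* We may assume $n>m$. For a vertex $v$, let $n_v$ be the number of leaves of its subtree, and let $\mathcal B_v$ be the value of that subtree. Call $v$ *large* if $n_v>m$. Among the children of each internal vertex, choose one with the most leaves and call it *heavy*. All other vertices, including the root, are *light*.

We estimate from the root downward. At a large light vertex, (B2) and (3) give
$$\|\mathcal B_v\|_S\le(n_vL)^{c_d}\|\mathcal B_v\|_{S_{p_0}}.$$
At every large vertex, we bound $\|\mathcal B_v\|_{S_{p_0}}$ by (B1), with the heavy child in $S_{p_0}$ and the light children in $S$. We stop at vertices that are not large. The result is
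$$\|\mathcal B_\tau\|_S\le\prod_{v\text{ large and light}}(n_vL)^{c_d}\ \prod_i\|\mathcal B_{\tau_i}\|_S .$$

If $v'$ is a light proper descendant of $v$, then $n_{v'}\le n_v/2$. So the light vertices with $2^jm<n_v\le2^{j+1}m$ have disjoint sets of leaves, and there are at most $n/(2^jm)$ of them. The logarithm of the first product is therefore at most
$$c_d\sum_{j\ge0}\frac n{2^jm}\log(2^{j+1}mL)\le6c_d\frac nm\log(mL).\qquad\square$$

### A norm on arrays

A *pairing* $\pi$ of a finite set $F$ is a possibly empty family of disjoint two-element subsets of $F$. Let $F_\pi$ be the set of unpaired elements. For $Y:(\mathbb Z^d)^F\to[0,\infty]$, define
$$\|Y\|_\pi=\sum_{\ell\in(\mathbb Z^d)^\pi}\Big(\sum_{k\in(\mathbb Z^d)^{F_\pi}}Y(\ell,k)^2\Big)^{1/2},\qquad\|Y\|_*=\max_\pi\|Y\|_\pi .$$
In $Y(\ell,k)$, both elements of a pair $e\in\pi$ receive the index $\ell_e$. These quantities are monotone and subadditive in $Y$.

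If $F$ is empty, then $Y$ is a number and $\|Y\|_*=Y$. If $|F|=1$, then $\|Y\|_*=\|Y\|_{\ell^2}$. For an $S$-valued array $A$, we write $\|A\|_\pi$ and $\|A\|_*$ for the norms of $k\mapsto\|A(k)\|_S$.

**Lemma 2.** *Let $F$ and $G$ be disjoint.*

*(a) For arrays $Y_1$ on $(\mathbb Z^d)^F$ and $Y_2$ on $(\mathbb Z^d)^G$, we have $\|Y_1\otimes Y_2\|_*\le\|Y_1\|_*\|Y_2\|_*$.*

*(b) For $Y$ on $(\mathbb Z^d)^{F\cup G}$ and pairings $\pi$ of $F$ and $\rho$ of $G$,*
$$\big\|\,k_F\mapsto\|Y(k_F,\cdot)\|_\rho\,\big\|_\pi\le\|Y\|_{\pi\cup\rho}.$$

*Proof.* (a) A pairing of $F\cup G$ consists of a pairing $\pi$ of $F$, a pairing $\rho$ of $G$, and some pairs joining $F$ to $G$. The $\ell^2$ norm in the unpaired indices factorizes. Fix the indices of $\pi$ and $\rho$, and apply Cauchy–Schwarz in the indices of the joining pairs. Summing over the fixed indices gives the bound $\|Y_1\|_\pi\|Y_2\|_\rho$.

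(b) By Minkowski's inequality, move the sum over the indices of $\rho$ outside the $\ell^2$ norm in the indices of $F_\pi$. $\square$

### A Gaussian estimate

Write $g^+=g$ and $g^-=\bar g$. We use two standard facts [11, Chapters 3 and 5]. The first is Wick's expansion:
$$\prod_{i\in G}g_{k_i}^{\epsilon_i}=\sum_\rho\ \prod_{\{i,i'\}\in\rho}\mathbf 1_{k_i=k_{i'}}\ :\!\prod_{i\in G_\rho}g_{k_i}^{\epsilon_i}\!:\ .\tag{4}$$
Here $\rho$ runs over the pairings of $G$ in which each pair has opposite signs. The second is that, for finitely supported scalar coefficients and $p\ge2$,
$$\Big\|\sum_kc(k):\!g_{k_1}^{\epsilon_1}\cdots g_{k_h}^{\epsilon_h}\!:\Big\|_{L^p(\Omega)}\le(p-1)^{h/2}\sqrt{h!}\,\|c\|_{\ell^2}.\tag{5}$$
This combines hypercontractivity with the $L^2$ formula for Wick products.

**Lemma 3.** *Let $F,G$ be disjoint, with $j=|G|\ge1$, and let $\max(q,r,p_0)\le p<\infty$. Let $A(k_F,k_G)\in S$ be deterministic, and zero for $k_G$ outside a finite set. Suppose that each function*
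$$Z(k_F)=\sum_{k_G}A(k_F,k_G)\prod_{i\in G}g_{k_i}^{\epsilon_i}$$
*has width at most $L$, where $L\ge1$. Then, for every pairing $\pi$ of $F$,*
$$\big\|\,\|Z\|_\pi\big\|_{L^p(\Omega)}\le L^{d/p}\big(C_d\sqrt{pj}\big)^j\|A\|_* .$$

*Proof.* Let $S'$ be $S_{p_0}$ or $S_p$. All exponents of $S'$ lie in $[2,p]$, so Minkowski's inequality gives
$$\|\cdot\|_{L^p_\omega S'}\le\|\cdot\|_{S'L^p_\omega},\qquad\|\cdot\|_{S'\ell^2}\le\|\cdot\|_{\ell^2S'}.$$
Fix $k_F$ and expand by (4). Use the triangle inequality in $\rho$ and in the paired indices. Then apply (5) in the unpaired indices, pointwise in $(t,x,y)$. Since $\|\cdot\|_{S'}\le\|\cdot\|_S$, we get
$$\|Z(k_F)\|_{L^p_\omega S'}\le\sum_\rho(pj)^{|G_\rho|/2}\|A(k_F,\cdot)\|_\rho .$$
By (3), the same bound holds with $S$ in place of $S'$, at the cost of a factor $C_dL^{d/p}$.

Since $p\ge2$, Minkowski's inequality lets us move the $L^p(\Omega)$ norm inside $\|\cdot\|_\pi$. Lemma 2(b) now gives
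$$\big\|\,\|Z\|_\pi\big\|_{L^p(\Omega)}\le C_dL^{d/p}\|A\|_*\sum_\rho(pj)^{|G_\rho|/2}.$$
At most $j^{(j-h)/2}$ pairings have a given unpaired set of size $h$. So the last sum is at most $(\sqrt j+\sqrt{pj})^j\le(2\sqrt{pj})^j$. $\square$

## 3. A simultaneous bound for all trees

Fix $\beta>1/2$ and put $w(a)=\log^\beta(e+a)$. Let $\lambda:\mathbb N_0\to[1,\infty)$ be nondecreasing; it will measure the rate of convergence of the truncations. Let $z_k\in S$ be deterministic, with $y$-frequencies in $k+[-1,1]^d$, and assume
$$\sum_kw(|k|)^2\lambda(|k|)^2\|z_k\|_S^2\le\Gamma^2 .$$
For integers $0\le a\le b$, set $Z_{a,b}=\sum_{a\le|k|<b}g_kz_k$.

**Proposition 4.** *There are constants $C_0,R_0$, depending only on $d,\beta,q,r,p_0$, with the following property. Let $R\ge R_0$. Outside an event of probability at most $e^{-R^2}$,*
$$\|\mathcal B_\tau(v_1,\dots,v_n)\|_S\le(C_0R\Gamma)^n$$
*holds simultaneously for all $0\le a\le b$, all $n$, all trees $\tau$ with $n$ leaves, and all choices $v_i\in\{Z_{0,a},\lambda(a)Z_{a,b}\}$.*

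*Proof.* By homogeneity we take $\Gamma=1$. Put $\phi_k=w(|k|)\lambda(|k|)z_k$, so that $\sum_k\|\phi_k\|_S^2\le1$.

**Configurations.** A *configuration* $\mathfrak c$ consists of integers $0\le a\le b$, a tree $\tau$, and one of three types for each leaf:

- a leaf of type 0 carries $Z_{0,a}$;
- a leaf of type 1 carries $\lambda(a)Z_{a,b}$;
- a *free* leaf $i$ carries $\phi_{k_i}$, where $k_i\in\mathbb Z^d$ is a variable.

Let $F$ be the set of free leaves. Evaluating the tree gives an $S$-valued array $\mathcal B_{\mathfrak c}(k_F)$. The free leaves hold places for Gaussians of higher frequency, which are inserted at later steps.

**Parameters.** Let $\delta=(2\beta-1)/4$ and $N_0=0$. For $l\ge1$ set
$$N_l=2^{2^l},\qquad\nu_l=2^{-\delta l},\qquad m_l=2^{(1+\delta)l},\qquad Q_l=R^22^{(1+3\delta)l}.$$
We take $R_0^2\ge\max(q,r,p_0)$. Then
$$\frac{\log(2m_lN_l)}{Q_l}\le\frac{\log(2m_lN_l)}{m_l}\le C\nu_l,\qquad\frac{\sqrt{Q_l}}{w(N_{l-1})}\le CR\,2^{-\delta l/2}.\tag{6}$$

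**Inductive claim.** We construct decreasing events $\Omega_l$, each depending only on $(g_k)_{|k|<N_l}$, such that $\Omega_0=\Omega$ and $\mathbb P(\Omega_{l-1}\setminus\Omega_l)\le e^{-R^2-l}$. On $\Omega_l$, every configuration with $b\le N_l$, with any number $n$ of leaves, will satisfy
$$\|\mathcal B_{\mathfrak c}\|_*\le K_l^n\,\alpha_l^{\,n-|F|}.\tag{7}$$
Here $K_0$ depends only on $d$, $\alpha_0=0$, $0^0=1$, and
$$K_l=e^{C\nu_l}K_{l-1},\qquad\alpha_l=\alpha_{l-1}+\varepsilon_l,\qquad\varepsilon_l=CR\,2^{-\delta l/2}.$$
In particular $\sup_lK_l\le C$ and $\sup_l\alpha_l\le CR$. The proposition follows by taking $F=\emptyset$ on $\bigcap_l\Omega_l$.

**The case $l=0$.** Here $a=b=0$, so $\mathcal B_{\mathfrak c}=0$ unless every leaf is free. If every leaf is free, Lemma 1 with $m=1$ and $L=2$ gives
$$\|\mathcal B_{\mathfrak c}(k_F)\|_S\le K_0^n\prod_i\|\phi_{k_i}\|_S .$$
Lemma 2(a) then gives (7).

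**Inductive step: small trees.** Assume (7) at level $l-1$. Let $\mathfrak c$ have $b\le N_l$ and $n\le m_l$. Put $a'=\min(a,N_{l-1})$ and $b'=\min(b,N_{l-1})$.

Split the input of each non-free leaf $i$ into a low part, containing the terms with $|k|<N_{l-1}$, and a high part. For type 0, the low part is $Z_{0,a'}$. For type 1, it is $\lambda(a)Z_{a',b'}=\lambda(a')Z_{a',b'}$; indeed, either $a'=a$ or both sides vanish. Since $\lambda\ge1$ is nondecreasing, in both cases the high part has the form
$$\sum_{N_{l-1}\le|k|<N_l}g_k\theta_k^i\phi_k,\qquad0\le\theta_k^i\le w(N_{l-1})^{-1},$$
with deterministic $\theta_k^i$. We set $\theta^i_k=0$ for all other $k$.

Expand $\mathcal B_{\mathfrak c}=\sum_GZ_G$, where $G$ is the set of non-free leaves that receive their high part. Let $\mathfrak c_G$ be the configuration obtained from $\mathfrak c$ by replacing $(a,b)$ with $(a',b')$ and making the leaves of $G$ free. Then
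$$Z_G(k_F)=\sum_{k_G}\mathcal B_{\mathfrak c_G}(k_F,k_G)\prod_{i\in G}\theta_{k_i}^ig_{k_i}^{\epsilon_i},$$
where the sign $\epsilon_i$ records whether $\mathcal B_\tau$ is linear or conjugate-linear in leaf $i$.

The array $\mathcal B_{\mathfrak c_G}$ depends only on $(g_k)_{|k|<N_{l-1}}$. It is therefore independent of the Gaussians displayed in this sum. On $\Omega_{l-1}$ it satisfies (7) at level $l-1$. Also, by (B2), each $Z_G(k_F)$ has width at most $2nN_l\le2m_lN_l$.

Suppose $j=|G|\ge1$. Condition on $(g_k)_{|k|<N_{l-1}}$ and apply Lemma 3 with
$$p=Q_l/n.$$
This choice is allowed because $p\ge R^2$, and it satisfies $pj\le Q_l$. On $\Omega_{l-1}$, for each pairing $\pi$ of $F$, the conditional $L^p$ norm of $\|Z_G\|_\pi$ is at most
$$(2m_lN_l)^{dn/Q_l}\Big(\frac{C_d\sqrt{Q_l}}{w(N_{l-1})}\Big)^jK_{l-1}^n\alpha_{l-1}^{n-|F|-j}\le\big(e^{C\nu_l}K_{l-1}\big)^n\varepsilon_l^{\,j}\alpha_{l-1}^{n-|F|-j}.$$
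Here we used (6). By Markov's inequality, the bound
$$\|Z_G\|_\pi\le\big(e^{(C+1)\nu_l}K_{l-1}\big)^n\varepsilon_l^{\,j}\alpha_{l-1}^{n-|F|-j}\tag{8}$$
fails with conditional probability at most
$$e^{-\nu_lnp}=\exp\big(-R^22^{(1+2\delta)l}\big).$$
For $G=\emptyset$, (8) holds on $\Omega_{l-1}$ by the inductive hypothesis.

We now count the triples $(\mathfrak c,G,\pi)$. There are at most $(N_l+1)^2$ pairs $(a,b)$. For each $n\le m_l$ there are at most $4^n$ trees, $5^n$ choices of the types together with $G$, and $n^n$ pairings. The total is at most
$$(N_l+1)^2\,m_l\,(20m_l)^{m_l}\le\exp\big(C'2^{(1+2\delta)l}\big).$$
Let $\Omega_l$ be the subset of $\Omega_{l-1}$ on which (8) holds for all these triples. If $R_0^2\ge2C'+1$, then
$$\mathbb P(\Omega_{l-1}\setminus\Omega_l)\le\exp\big(-(R^2-C')2^{(1+2\delta)l}\big)\le e^{-2l(R^2-C')}\le e^{-R^2-l}.$$
Summing (8) over $G$ by the binomial theorem, we obtain on $\Omega_l$
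$$\|\mathcal B_{\mathfrak c}\|_*\le\big(e^{(C+1)\nu_l}K_{l-1}\big)^n\alpha_l^{n-|F|}\qquad(b\le N_l,\ n\le m_l).\tag{9}$$

**Inductive step: large trees.** Let $b\le N_l$ and $n>m_l$. For each $k_F$, apply Lemma 1 with $m=m_l$ and $L=2N_l$. The resulting subtrees do not depend on $k_F$. Write $\mathfrak c_i$ for the configurations induced on them, and $F_i$ for their sets of free leaves. By (6),
$$\|\mathcal B_{\mathfrak c}(k_F)\|_S\le e^{C\nu_ln}\prod_i\|\mathcal B_{\mathfrak c_i}(k_{F_i})\|_S .$$
Take the norm $\|\cdot\|_*$, and use Lemma 2(a) and (9). This proves (7) at level $l$ on the same event $\Omega_l$. $\square$

## 4. Proofs of Theorems A and C

### Linear estimates

Let $U(t)$ be the linear group and $I$ the time interval. For (1), take $\kappa=3$ and $d=1$. Define
$$\mathcal D(u_1,\dots,u_\kappa)(t)=-i\mu\int_0^tU(t-t')\,[u_1\bar u_2u_3\cdots\bar u_{\kappa-1}u_\kappa](t')\,dt'.$$
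Let $E=C_b(I;L^2)\cap S_{p_0}$, with the maximum of the two norms. In each of the three settings below, for every $j$,
$$\|U(t)h\|_E\le C\|h\|_{L^2},\qquad\|\mathcal D(u_1,\dots,u_\kappa)\|_E\le\vartheta\|u_j\|_{S_{p_0}}\prod_{i\ne j}\|u_i\|_S,\tag{10}$$
with $C$ independent of $I$.

*Theorem A.* Take $I=[-T,T]$, $S_p=L^8_tL^4_xL^p_y$ and $p_0=2$. The operator $e^{-it|D_y|}$ is unitary on $L^2_y$. Hence Minkowski's inequality and the one-dimensional Strichartz estimates for the admissible pair $(8,4)$ give the first bound in (10), as well as
$$\Big\|\int_0^tU(t-t')H(t')\,dt'\Big\|_E\le C\|H\|_{L^{8/7}_tL^{4/3}_xL^2_y}\tag{11}$$
(compare [5, Lemma 2.1]). Hölder's inequality gives (10) with $\vartheta=C|\mu|T^{1/2}$.

*Theorem C(1).* Take $I=[-T,T]$ with the measure $dt/(2T)$, $S_p=L^\kappa_tL^p_y$ and $p_0=2$. Unitarity and Hölder's inequality give (10) with $\vartheta=2|\mu|T$.

*Theorem C(2).* Take $I=\mathbb R$ and $S_p=L^\kappa_tL^p_y$, and define $p_0$ by $\frac2\kappa+\frac d{p_0}=\frac d2$. Since $\kappa\ge1+4/d$, we have $2<p_0\le2\kappa$. So the exponent $p_1$ defined by $\frac1{p_0}+\frac{\kappa-1}{p_1}=\frac12$ satisfies $p_1\ge p_0$. Estimate the product in $L^1_tL^2_y$, with $u_j$ in $S_{p_0}$ and the other factors in $S_{p_1}$. The Strichartz estimate for $(\kappa,p_0)$ gives (10) with $\vartheta=C|\mu|$.

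In every setting, $\mathcal B=\vartheta^{-1}\mathcal D$ satisfies (B1) and (B2). Put $z_k=U(t)P_kf$. By (3) and (10), $\|z_k\|_S\le C\|P_kf\|_{L^2}$. Choose the weights as follows.

- If $X=\mathcal H^s$ or $H^s$, take $\beta=1$ and $\lambda(a)=\dfrac{(1+a)^s}{1+s\log(1+a)}$.
- If $X=\mathcal L^\gamma$, take $\beta\in(1/2,\gamma)$ and $\lambda(a)=\log^{\gamma-\beta}(e+a)$.

In both cases $\lambda$ increases from $1$ to $\infty$, and Proposition 4 applies with $\Gamma=C\|f\|_X$, independently of $I$.

The frequency supports of the $P_k$ have bounded overlap, so
$$\|f^\omega-f_N^\omega\|_X^2\le C\sum_{|k|\ge N}|g_k|^2\|P_kf\|_X^2 .$$
Thus $f_N^\omega\to f^\omega$ in $X$, almost surely and in $L^p(\Omega)$ for every $p<\infty$.

### Existence and uniqueness

Put $M=C_0R\Gamma$. We work on the good event of Proposition 4 and assume
$$\kappa\,\vartheta\,(16M)^{\kappa-1}\le\tfrac12.\tag{12}$$
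Define
$$u_a=\sum_\tau\vartheta^{(n-1)/(\kappa-1)}\mathcal B_\tau(Z_{0,a},\dots,Z_{0,a}),$$
where $n$ is the number of leaves of $\tau$. A tree with $n$ leaves contributes at most $16M\cdot16^{-n}$ in $S$. Hence the series converges absolutely, and $\|u_a\|_S\le16M$. Grouping the trees by the subtrees at the children of the root, and using (10), gives
$$u_a=U(t)f_a^\omega+\mathcal D(u_a,\dots,u_a)\in E .$$

By (10), a tree with $n>1$ leaves also contributes at most $16M\cdot16^{-n}$ in $C_tL^2$. Its $y$-frequencies lie in $[-na,na]^d$. Therefore $u_a\in C_tL^2_xH^m_y$ for every $m$.

For $b\ge a$, substitute $Z_{0,b}=Z_{0,a}+Z_{a,b}$ in each tree. The difference of the two values of the tree is a sum of $2^n-1$ terms, each with at least one input $Z_{a,b}$. By Proposition 4,
$$\text{a tree with $n$ leaves contributes at most }\ \frac{16M\cdot8^{-n}}{\lambda(a)}\ \text{ to }\|u_b-u_a\|_S.\tag{13}$$
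So $(u_a)$ is Cauchy in $S$. Its limit $u$ satisfies
$$\|u\|_S\le16M,\qquad\|u-u_a\|_S\le16M/\lambda(a).\tag{14}$$
By (10), $u\in E$ and $u=U(t)f^\omega+\mathcal D(u,\dots,u)$. By (10) and (12),
$$\|u-u_a\|_E\le C\|f^\omega-f_a^\omega\|_{L^2}.\tag{15}$$

For uniqueness, suppose two solutions in $E\cap S$ agree at a time $t_0$. Since $q<\infty$, their $S$-norms on a short interval around $t_0$ are small. Estimate (10), with initial time $t_0$, shows that they agree on that interval. By continuity and connectedness they agree on $I$.

### Sobolev regularity

Let $v^h$ denote the translate of $v$ by a spatial vector $h$, and let $\Delta_hv=v^h-v$. Then
$$\Delta_hu=U(t)\Delta_hf^\omega+\sum_{j=1}^\kappa\mathcal D(u^h,\dots,u^h,\Delta_hu,u,\dots,u),$$
with $\Delta_hu$ in position $j$. The same identity holds for $u_a$. From (10) and (12),
$$\|\Delta_hu\|_E\le C\|\Delta_hf^\omega\|_{L^2},\tag{16}$$
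and likewise for $u_a$.

Now subtract the two identities. The terms containing $\Delta_h(u-u_a)$ are absorbed by (12). Every other nonlinear term contains $\Delta_hu$ and one factor $u-u_a$ or its translate. So (14) and (16) give
$$\|\Delta_h(u-u_a)\|_E\le C\|\Delta_h(f^\omega-f_a^\omega)\|_{L^2}+C\lambda(a)^{-1}\|\Delta_hf^\omega\|_{L^2}.\tag{17}$$

For $0<\theta<1$, the squared $\dot H^\theta$ norm in a variable ranging over $\mathbb R^{d'}$ is a constant times
$$\int_{\mathbb R^{d'}}\|\Delta_hv\|_{L^2}^2\,|h|^{-d'-2\theta}\,dh .$$
Also $\|\partial_xv\|_{L^2}=\sup_h|h|^{-1}\|\Delta_hv\|_{L^2}$, with translations in $x$. Hence, for $X=\mathcal H^s$ or $H^s$, (15) and (17) give
$$\|u-u_a\|_{L^\infty_tX}\le C\|f^\omega-f_a^\omega\|_X+C\lambda(a)^{-1}\|f^\omega\|_X.\tag{18}$$

Continuity in time in the fractional norms follows from (16) and dominated convergence in $h$. For $X=\mathcal H^{1/2}$ we also need continuity of $\partial_xu$. By (16), the $x$-difference quotients of $|u|^2u$ are bounded in the reflexive space $L^{8/7}_tL^{4/3}_xL^2_y$. So $\partial_x(|u|^2u)$ belongs to that space, and (11) gives $\partial_xu\in C_tL^2$. The same arguments apply to $u_a$.

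### The norm $L^8_tL^4_xW_y^{\sigma,\infty}$

Let $X=\mathcal H^s$ and $0<\sigma<s$. If $v$ has $y$-frequencies in $[-L,L]$ with $L\ge1$, then $\|\langle D_y\rangle^\sigma v\|_{S_\infty}\le C_\sigma L^\sigma\|v\|_{S_\infty}$. Applying this to each tree shows that $\langle D_y\rangle^\sigma u_a\in S_\infty$. Combined with (13), it gives for $a\ge1$
$$\|\langle D_y\rangle^\sigma(u_{2a}-u_a)\|_{S_\infty}\le\frac{CM}{\lambda(a)}\sum_n2^{-n}(2na)^\sigma\le\frac{CMa^\sigma}{\lambda(a)}.$$
Summing over $a=2^jN$, $j\ge0$, we obtain
$$\|u-u_N\|_{L^8_tL^4_xW_y^{\sigma,\infty}}\le CMN^{\sigma-s}\log(e+N).\tag{19}$$

### Choice of the interval

For Theorems A and C(1), and each integer $R\ge R_0$, choose $T_R$ so that equality holds in (12). This gives, respectively,
$$T_R=c(R\|f\|_X)^{-4}\qquad\text{and}\qquad T_R=c(R\|f\|_X)^{-(\kappa-1)}.$$
Apply Proposition 4 on $[-T_R,T_R]$ with parameter $R$. Let $\mathcal R(\omega)$ be the least $R$ whose good event contains $\omega$. Then $\mathbb P(\mathcal R>R)\le e^{-R^2}$ for all integers $R\ge R_0$. So $T^\omega=T_{\mathcal R(\omega)}$ satisfies the stated tail bounds.

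The almost sure assertions follow from the preceding subsections. Since $\mathcal R$ and $\|f^\omega\|_X$ have all moments, (18) and (19) also give convergence in $L^p(\Omega)$. This proves Theorems A and C(1).

For Theorem C(2), condition (12) holds on $I=\mathbb R$ with $R=c/\|f\|_X$. If this $R$ is smaller than $R_0$, the probability bound is trivial once $C$ is large. Otherwise we obtain a global solution outside an event of probability at most $e^{-R^2}$. Its nonlinearity lies in $L^1_tL^2_y$, so $U(-t)u(t)$ converges in $L^2$ as $t\to\pm\infty$. If $X=H^s$, then (16) and dominated convergence in $h$ give convergence in $H^s$. $\square$

**Sharpness of $\gamma>1/2$ in Theorem C(1).** Take $d=1$, $\Phi=0$, $\kappa=3$ and $\mu=i$. The equation is $\partial_tu=|u|^2u$, which has no forward solution for essentially unbounded data. Let $\psi$ be a Schwartz function with no zero on $[0,2\pi]$ and with spectrum in $\{\varphi=1\}$. Put
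$$f=\psi(y)\sum_{j\ge2}\frac{e^{i2^jy}}{j\log j}\in\mathcal L^{1/2}.$$
Almost surely $\sum_j|g_{2^j}|/(j\log j)=\infty$. By Sidon's theorem, a bounded lacunary Fourier series has summable coefficients. Hence $f^\omega$ is almost surely essentially unbounded.

## 5. Proof of Theorem B

Choose $r_0>0$ such that $\varphi=1$ on $[-r_0,r_0]$. The other integer translates of $\varphi$ vanish there. Fix a real Schwartz function $\psi$ on $\mathbb R^2$ with $\psi(0)=1$ and spectrum in $[-r_0,r_0]^2$.

The next lemma shows that a large wave of high frequency amplifies the low frequencies.

**Lemma 5.** *Let $(h,B,\theta)$ range over a bounded subset of $\mathcal S\times\mathcal S\times(0,\infty)$, and put $V=\mu|B|^2$. There is a constant $K$ such that the following holds for all $\Lambda\ge K$ and $k\ge\Lambda^2$. The smooth solution of (1) with data $h+\Lambda Be^{iky}$ exists on $[0,\theta/\Lambda^2]$, and*
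$$\big|\big\langle u(\theta/\Lambda^2)-(1-i\theta V)e^{-i\theta V}h,\ \psi\big\rangle\big|\le K/\Lambda .$$

*Proof.* The group $U(t)$ is isometric on the Wiener algebra $W=\mathcal FL^1(\mathbb R^2)$. So (1) is locally well-posed in $W$, and a solution continues as long as its $W$-norm is bounded. Since $W\subset L^\infty$, all Sobolev regularity persists. The constants below depend on the bounded set, but not on $\Lambda\ge1$ or $k$.

Put $\zeta=\Lambda^2t$ and $\mathbf e=e^{ik(y-t)}$. Define $v=b_0+\Lambda b_1\mathbf e+b_2\mathbf e^2$, where
$$b_1=Be^{-i\zeta V},\qquad b_0=(1-i\zeta V)e^{-i\zeta V}h,\qquad b_2=-i\mu\zeta B^2\bar h\,e^{-i\zeta V}.$$
Then $v(0)=u(0)$. Direct differentiation gives
$$\begin{aligned}
i\partial_\zeta b_1&=\mu|b_1|^2b_1,\\
i\partial_\zeta b_0&=\mu(2|b_1|^2b_0+b_1^2\bar b_2),\\
i\partial_\zeta b_2&=\mu(2|b_1|^2b_2+b_1^2\bar b_0).
\end{aligned}$$
These equations account for all terms of order $\Lambda^3$ and $\Lambda^2$ in $\mu|v|^2v$. For $j\ge0$,
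$$(i\partial_t-|D_y|)(b\,\mathbf e^j)=\mathbf e^j\,(i\partial_t+jk-|D_y+jk|)b,\qquad\big|jk-|\eta+jk|\big|\le|\eta| .$$
The $b_j$ are bounded in $\mathcal S$ for $0\le\zeta\le\theta$. It follows that $\|v\|_W\le C\Lambda$ and
$$\|(i\partial_t+\partial_x^2-|D_y|)v-\mu|v|^2v\|_W\le C\Lambda .$$
As long as $\|u-v\|_W\le1$, Duhamel's formula gives
$$\|(u-v)(t)\|_W\le C\Lambda t+C\Lambda^2\int_0^t\|(u-v)(t')\|_W\,dt'.$$
By Gronwall's inequality and continuity, for large $\Lambda$ the solution exists on $[0,\theta/\Lambda^2]$, and $\|u-v\|_W\le C/\Lambda$ there. Finally, one integration by parts in $y$ gives
$$|\langle\Lambda b_1\mathbf e+b_2\mathbf e^2,\psi\rangle|\le C\Lambda/k\le C/\Lambda.\qquad\square$$

**Construction of $f$.** We take
$$f=\sum_{j\ge0}\Lambda_j\psi_je^{ik_jy},\qquad\psi_j=\psi(\cdot/L_j),$$
with $k_0=0$ and $\Lambda_0=L_0=1$. Suppose the parameters with index less than $j$ have been chosen. Consider the bounded subset of $\mathcal S$
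$$\mathcal K_j=\Big\{\sum_{m<j}c_m\Lambda_m\psi_me^{ik_my}:\ |c_m|\le j\Big\}.$$
We choose the next parameters in the following order.

1. Choose $L_j\ge1$ so large that, for all $h\in\mathcal K_j$,
$$\big|\big\langle\big[(1-i\mu j\psi_j^2)e^{-i\mu j\psi_j^2}-(1-i\mu j)e^{-i\mu j}\big]h,\psi\big\rangle\big|\le1 .$$
This is possible by dominated convergence, because $\mathcal K_j$ is bounded in $L^\infty$.
2. Choose $\Lambda_j\ge\max(K,j^2)$. Here $K$ is the constant of Lemma 5 for $h\in\mathcal K_j$, $B=c\psi_j$ with $|c|\le j$, and $\theta\le j^3$.
3. Choose an integer $k_j\ge\max(\Lambda_j^2,k_{j-1}+3)$ with $(\log k_j)^{1/j}\ge2^j\Lambda_j\|\psi_j\|_{L^2}$.

The last condition gives $f\in\mathcal L^\gamma$ for every $\gamma<0$. Moreover $P_{k_j}f=\Lambda_j\psi_je^{ik_jy}$, and all other $P_kf$ vanish.

**Divergence.** Almost surely $g_0\ne0$. By the Borel–Cantelli lemma, almost surely for all large $j$,
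$$\max_{m\le j}|g_{k_m}|\le j,\qquad|g_{k_j}|\ge1/j .$$
For such $j$ and $k_j<N\le k_{j+1}$, we have
$$f_N^\omega=h+\Lambda_jg_{k_j}\psi_je^{ik_jy},\qquad h\in\mathcal K_j.$$
Since the spectra are disjoint, $\langle h,\psi\rangle=g_0\|\psi\|_{L^2}^2$.

Apply Lemma 5 with $B=g_{k_j}\psi_j$ and $\theta=j/|g_{k_j}|^2\le j^3$. Then $\theta V=\mu j\psi_j^2$. At the time $t_N=\theta/\Lambda_j^2\le1/j$ we obtain
$$|\langle u_N(t_N),\psi\rangle|\ge|\mu|\,j\,|g_0|\,\|\psi\|_{L^2}^2-2 .$$
The right side tends to infinity as $N\to\infty$. $\square$
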